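# Distance suffices: randomly punctured codes have the local thresholds of random linear codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random puncturings of Reed–Solomon codes and of algebraic-geometry (AG) codes are known to have the same threshold rates as random linear codes for local properties. The proofs rely on the algebra of these families. We prove the same statement for *every* linear code of relative distance at least $1-\eta$, where the constant $\eta$ is independent of the field and the length. This gives list recovery and proximity gaps up to capacity for all such codes. It also proves the relaxed form of the "ultimate GM-MDS conjecture" of Brakensiek, Dhar and Gopi, and answers a question of Brakensiek, Dhar, Gopi and Zhang on duals of AG codes. The proof adapts the small determining set of Ferber, Kwan and Sauermann to a dimension count.

## 1. Introduction

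### 1.1 The problem

A *profile* of locality $d$ is a sequence $V=(V_1,\dots,V_n)$ of subspaces of $\mathbb F^d$. A linear code $C\subseteq\mathbb F^n$ *contains* $V$ if it has distinct codewords $c_1,\dots,c_d$ with $(c_1[i],\dots,c_d[i])\in V_i$ for all $i$. Many properties, including list recoverability, say that a code contains no profile from a given family $\mathcal F$. These are the local coordinate-wise linear properties of Levi, Mosheiff and Shagrithaya [LMS].

Let $\pi_i:\mathbb F^d\to\mathbb F^d/V_i$ be the quotient map. For a subspace $U\subseteq \mathbb F^d$ put
$$r(U)=\sum_{i=1}^n\dim\pi_i(U).$$
Call $U$ *separating* if it lies in no hyperplane $\{x_a=x_b\}$ with $a\ne b$. By [LMS], over a large field the threshold rate at which a random linear code contains a member of $\mathcal F$ is
$$R_{\mathcal F}=\min_{V\in\mathcal F}\ \min_{U\text{ separating}}\ \max_{W\subsetneq U}\ \frac{r(U)-r(W)}{n(\dim U-\dim W)}.$$

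Now take a long "mother" code and keep $n$ random coordinates. Does large distance alone force the punctured code to have the same thresholds, or is algebraic structure needed?

Brakensiek, Dhar and Gopi ask a version of this for zero patterns of generator matrices. Their *ultimate GM-MDS conjecture* [BDG, Conjecture 7.1] predicts that a random puncturing of any sufficiently long MDS code is higher-order MDS. They also ask what happens when different columns come from different varieties.

### 1.2 Previous results

**Algebraic mother codes.** Brakensiek, Gopi and Makam [BGM] used the GM-MDS theorem to show that generic Reed–Solomon codes achieve list-decoding capacity. Guo and Zhang [GZ] and Alrabiah, Guruswami and Li [AGL] reduced the field size to quadratic and then linear. The GM-MDS theorem was extended to generic points of one irreducible variety in [BDG] and applied to AG codes in [BDGZ]. The latter paper asks whether *duals* of punctured AG codes achieve capacity, and give relaxed maximally recoverable tensor codes, over small fields.

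The threshold $R_{\mathcal F}$ was established for random Reed–Solomon codes in [LMS], with corrections and improvements in [GGSW, YZ]. Yuan and Zhu [YZ] established it for one-point AG codes.

**Arbitrary mother codes.** Rudra and Wootters [RW], Ferber, Kwan and Sauermann [FKS], and Goldberg, Shangguan and Tamo [GST] obtained bounds from distance alone, but these fall short of capacity. At radius $\rho$, the rates in [GST] approach $(1-\rho)/(1+\rho)$ for list decoding and $(1-\rho)/(\ell+\rho)$ for recovery from lists of size $\ell$. Capacity is $1-\rho$.

Guruswami and Mosheiff [GM] transfer local properties from random linear codes over $\mathbb F_q$ when the mother code has low bias or distance very close to $1-1/q$. Their requirements become stricter as $q$ grows and, as they point out, cannot be met when $q>n$.

### 1.3 New results

A finitely supported distribution on $\mathbb F^k$ is *$\eta$-spread* if every proper linear subspace has probability at most $\eta$. An *$\eta$-sample* is a random $k\times n$ matrix $G$, with columns $v_1,\dots,v_n$, of either of the following kinds.

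* **(P)** Take a generator matrix of any linear code of dimension $k$, length $N\ge n$ and distance at least $(1-\eta)N$. Keep a uniformly random ordered $n$-tuple of distinct coordinates.
* **(I)** Draw the $v_i$ independently from $\eta$-spread distributions $\mu_i$, which may all differ.

Let $C$ be the row space of $G$, and let $R=k/n$.

In Theorems A–C we assume $0<\varepsilon<1$, $\Gamma\ge1$ and $2\le k<(1-\varepsilon)n$. The word **typically** means the following. There is a number $T$, bounded by an absolute polynomial in $\Gamma$, $1/\varepsilon$ and whichever of $d,\ell,L,m$ occur, such that the conclusion holds with probability at least $1-e^{-\Gamma n}$ whenever $n\ge T$ and $G$ is an $e^{-T}$-sample.

In particular, $T$ is independent of the field, and an MDS mother code need only have length $O(n)$.

**Theorem A (universal thresholds).** Let $d\ge2$, and let $\mathcal F$ be a nonempty family of at most $e^{\Gamma n}$ profiles of locality $d$ over $\mathbb F_q$.

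1. If $R\le R_{\mathcal F}-\varepsilon$, then typically $C$ contains no member of $\mathcal F$.
2. If $R\ge R_{\mathcal F}+\varepsilon$, then typically $C$ contains a member of $\mathcal F$.

Write $G_A$ for the span of the columns indexed by $A$. Let $\widetilde G$ be a $k\times n$ matrix of independent indeterminates.

**Theorem B (relaxed ultimate GM-MDS).** Over any field, typically the following hold simultaneously for all $p\le\ell$ and all $A_1,\dots,A_p\subseteq[n]$.

1. $\left|\dim\bigcap_aG_{A_a}-\dim\bigcap_a\widetilde G_{A_a}\right|\le\varepsilon n$.
2. Suppose positive integers $t_1,\dots,t_p$ satisfy
$$\sum_{a\in I}t_a+\Big|\bigcap_{a\in I}A_a\Big|\le k-\varepsilon n\qquad\text{for all nonempty }I\subseteq[p].$$
Then $C$ has a generator matrix with disjoint groups of $t_1,\dots,t_p$ rows such that group $a$ vanishes on $A_a$.

**Theorem C (consequences).** Over $\mathbb F_q$, each of the following typically holds.

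1. $C$ is average-radius list-decodable with list size $L$ and radius $\frac L{L+1}(1-R-\varepsilon)$.
2. $C$ is $(1-R-\varepsilon,\ell,L)$-list-recoverable, where $L=\lceil(\ell/(R+\varepsilon))^{4(R+\varepsilon)/\varepsilon}\rceil$.
3. Fix any linear code $C_1$ of length $m$. Then $C_1\otimes C$ corrects every erasure pattern corrected by $C_1\otimes C'$ for some length-$n$ code $C'$ of dimension at least $k+\varepsilon n$, even over an extension field.
4. *(Mutual correlated agreement.)* Suppose $q\le2^n$. For $u_0,u_1\in\mathbb F_q^n$, call $\alpha\in\mathbb F_q$ *bad* if there is a set $S$ of at least $k+\varepsilon n$ coordinates such that $(u_0+\alpha u_1)|_S\in C|_S$ but $u_0|_S,u_1|_S$ are not both in $C|_S$. Then every pair $u_0,u_1$ has $O(n/\varepsilon^4)$ bad values.

**Corollary D.** The conclusions of Theorems A–C hold for duals of randomly punctured AG codes on suitable curves, over fields of size independent of $n$.

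The precise hypotheses are in Section 5. Parts 1 and 3 of Theorem C then answer both halves of the question in [BDGZ].

**What is not claimed.** We do not prove the exact ($\varepsilon=0$) conjecture of [BDG]. In the range $N=O(n)$ some slack is necessary: the mother code may be Reed–Solomon over a field of size $O(n)$, whereas MDS(3) codes of constant rate need exponentially large fields [BDG2]. For Reed–Solomon and AG codes themselves, the earlier papers give better constants than ours.

### 1.4 Method and credit

The key idea of [FKS] is to find, by random sampling, a small set $Z$ of indices that determines an entire bad configuration through the distance of the code. The indices outside $Z$ are then charged against what has been determined.

We apply this idea to a linear space of configurations. A small random set $Z$ fixes the values of this space at many positions of the mother code. Distance then bounds its dimension from above, while each index outside $Z$ contributes to a lower bound.

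Exposing columns one at a time with slack comes from [GZ, AGL]. The leave-one-out averaging is in the spirit of the area theorem for erasure channels. The potential and quotient in Section 3 come from [LMS], and nested subcodes are used similarly in [GGSW, YZ]. The reduction of correlated agreement to collinearity follows [GG].

## 2. The rank theorem

For a profile $V$ and columns $v_1,\dots,v_n$, define
$$K_A=\{X\in\mathbb F^{d\times k}:Xv_j\in V_j\text{ for all }j\in A\},\qquad K=K_{[n]}.$$
The rows of $X\in K$ are messages whose codewords satisfy the profile.

**Theorem 1.** Let $\mathbb F$ be any field, $d,k\ge1$, $0<\varepsilon\le1$ and $\Gamma\ge1$. Put $T_0=4\Gamma(20d/\varepsilon)^8$. Let $G$ be an $\eta$-sample of kind (I), with $n\ge T_0$ and $\eta\le e^{-T_0}$. If
$$r(U)\ge(k+\varepsilon n)\dim U\qquad\text{for every subspace }U\subseteq\mathbb F^d,\tag{1}$$
then $\Pr[K\ne0]\le e^{-\Gamma n}$.

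The rest of this section is the proof.

### Notation

Put $\kappa=k+\varepsilon n$. Since $r(U)\le n\dim U$, (1) gives $\kappa\le n$. Set
$$\delta=\frac{\varepsilon}{20d},\qquad\beta=\frac{\Gamma+1}{\delta^2},\qquad s=\frac{16\beta d}{\delta^2}.$$
Then $T_0=4\Gamma\delta^{-8}$, $s\le1.6\,\Gamma\delta^{-5}$ and $\ln(2/\delta^3)\le\delta^{-3}$. The assumptions on $n$ and $\eta$ therefore give
$$\delta^3n\ge2(s+1),\qquad\eta<\tfrac12e^{-\beta d}(\delta^3/2)^s.\tag{2}$$

For a subspace $M\subseteq\mathbb F^{d\times k}$ and $w\in\mathbb F^k$, define
$$\rho_i(M,w)=\dim\{\pi_iXw:X\in M\},\qquad\sigma_i(M)=\dim\{\pi_iX:X\in M\},$$
$$h_i(M)=-\frac1\beta\ln\mathbb E_{w\sim\mu_i}\,e^{-\beta\rho_i(M,w)}.$$
Thus $h_i(M)$ is a soft minimum of the ranks $\rho_i(M,w)$. Both $\rho_i$ and $h_i$ lie in $[0,d]$ and are nondecreasing in $M$.

**Lemma 2.** Under (1), every subspace $M$ satisfies $\sum_i\sigma_i(M)\ge\kappa\dim M$.

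*Proof.* Let $U_a$ be the space of $a$-th columns of those $X\in M$ whose first $a-1$ columns vanish. Filtering by the first nonzero column gives $\dim M=\sum_a\dim U_a$ and $\sigma_i(M)\ge\sum_a\dim\pi_i(U_a)$. Sum over $i$ and apply (1) to each $U_a$. ∎

### Step 1: one likely event

For $j\in A\subseteq[n]$, let
$$D(A,j)=\max\{0,\ h_j(K_{A\setminus j})-\rho_j(K_{A\setminus j},v_j)\}.$$
For a permutation $\tau$ of $[n]$, let $A_m=\{\tau(1),\dots,\tau(m)\}$ and $Y_\tau=\sum_{m=1}^nD(A_m,\tau(m))$.

Condition on the columns indexed by $A\setminus j$. This fixes $K_{A\setminus j}$, while $v_j$ still has law $\mu_j$. By the definition of $h_j$, the conditional expectation of $e^{\beta D(A,j)}$ is at most
$$1+\mathbb E_{v_j}\,e^{\beta(h_j(K_{A\setminus j})-\rho_j(K_{A\setminus j},v_j))}=2.$$
Exposing the columns in the order $\tau$ gives $\mathbb Ee^{\beta Y_\tau}\le2^n$.

Let $Y$ be the average of $Y_\tau$ over all $\tau$. By convexity, $\mathbb Ee^{\beta Y}\le2^n$. Markov's inequality shows that, with probability at least $1-e^{-\Gamma n}$,
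$$Y\le(\Gamma+1)n/\beta=\delta^2n.\tag{3}$$

**Fix any outcome satisfying (3), and suppose $K\ne0$.** We derive a contradiction.

### Step 2: a stable set of constraints

For $j\in A$ put $\Delta_i(A,j)=h_i(K_{A\setminus j})-h_i(K_A)\ge0$. Along any permutation these differences telescope, so
$$\sum_m\sum_i\Delta_i(A_m,\tau(m))\le nd.$$

Choose $m$ uniformly among the largest $\lceil\delta n\rceil$ elements of $[n]$, and then choose a uniformly random $m$-subset $A$. For a uniform permutation conditioned on $A_m=A$, the element $\tau(m)$ is uniform in $A$. Hence every nonnegative function $g$ satisfies
$$\mathbb E_A\sum_{j\in A}g(A,j)\le\frac1\delta\,\mathbb E_\tau\sum_{m=1}^ng(A_m,\tau(m)).$$
The right side is at most $\delta n$ for $g=D$, and at most $nd/\delta$ for $g=\sum_i\Delta_i$. Divide the two sums by these bounds and add them. The result has expectation at most 2, so some $A$ satisfies
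$$|A|\ge(1-\delta)n,\qquad\sum_{j\in A}D(A,j)\le2\delta n,\qquad\sum_{i=1}^n\sum_{j\in A}\Delta_i(A,j)\le\frac{2nd}\delta.\tag{4}$$
Fix this $A$ and write
$$Q=K_A,\qquad Q_j=K_{A\setminus j},\qquad h_i=h_i(Q),\qquad H=\sum_{i=1}^nh_i.$$

Since $Q\supseteq K\ne0$, some $X\in Q$ has a nonzero column. Applying (1) to the span of that column shows that $\pi_iX\ne0$ for at least $\kappa$ indices $i$. For each such $i$, we have $\rho_i(Q,w)\ge1$ for all $w$ outside a proper subspace. Thus $e^{-\beta h_i}\le\eta+e^{-\beta}\le2e^{-\beta}$, and so $h_i\ge1/2$. Therefore
$$H\ge\kappa/2.\tag{5}$$

### Step 3: a small determining set for most indices

For $Z\subseteq[n]$, define
$$M(Z)=Q+\sum_{j\in A\setminus Z}Q_j.$$
This space shrinks as $Z$ grows.

**Lemma 3.** For all but at most $\delta n$ indices $i$, there is a set $Z_i\subseteq[n]$ with $|Z_i|\le\delta^3n$ and $\sigma_i(M(Z_i))\le k(h_i+\delta)$.

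*Proof.* Define a probability distribution
$$\nu_i(w)=\mu_i(w)\,e^{\beta(h_i-\rho_i(Q,w))}.$$
It satisfies
$$\nu_i\le e^{\beta d}\mu_i,\qquad\nu_i\{w:\rho_i(Q,w)>h_i+\delta\}\le e^{-\beta\delta}\le\tfrac14.\tag{6}$$
Let
$$P_i(w)=\{j\in A:\rho_i(Q_j,w)>\rho_i(Q,w)\}$$
be the set of constraints whose removal is visible at $w$. Ranks are integers and $e^{-\beta}\le1/2$, so
$$e^{-\beta\Delta_i(A,j)}=\mathbb E_{w\sim\nu_i}\,e^{-\beta(\rho_i(Q_j,w)-\rho_i(Q,w))}\le1-\tfrac12\nu_i\{w:j\in P_i(w)\}.$$
It follows that $\nu_i\{w:j\in P_i(w)\}\le2\beta\Delta_i(A,j)$. By (4),
$$\sum_i\mathbb E_{\nu_i}|P_i(w)|\le4\beta nd/\delta.$$
So all but at most $\delta n$ indices $i$ satisfy $\mathbb E_{\nu_i}|P_i(w)|\le4\beta d/\delta^2=s/4$.

Fix such an $i$. By (6) and Markov's inequality, the set
$$\Omega=\{w:\rho_i(Q,w)\le h_i+\delta,\ |P_i(w)|\le s\}$$
has $\nu_i(\Omega)\ge1/2$.

Choose $Z_i$ uniformly among the subsets of $[n]$ of size $z=\lfloor\delta^3n\rfloor$. By (2), it contains any given set of size at most $s$ with probability at least $((z-s)/n)^s\ge(\delta^3/2)^s$. By averaging, (6) and (2), some choice of $Z_i$ satisfies
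$$\mu_i\{w\in\Omega:P_i(w)\subseteq Z_i\}\ge\tfrac12e^{-\beta d}(\delta^3/2)^s>\eta.$$
Since $\mu_i$ is $\eta$-spread, this set contains a basis $w_1,\dots,w_k$ of $\mathbb F^k$.

For $j\in A\setminus Z_i$ we have $j\notin P_i(w_a)$, so the nested spaces $\pi_iQw_a\subseteq\pi_iQ_jw_a$ are equal. Summing over $j$ gives $\pi_iM(Z_i)w_a=\pi_iQw_a$. A linear map is determined by its values on a basis, and therefore
$$\sigma_i(M(Z_i))\le\sum_{a=1}^k\rho_i(Q,w_a)\le k(h_i+\delta).\qquad∎$$

### Step 4: one set that serves all these indices

Choose $Z\subseteq[n]$ minimizing
$$\dim M(Z)+(d/\delta)|Z|,$$
and put $M=M(Z)$. Comparison with the empty set gives $(d/\delta)|Z|\le kd$, so $|Z|\le\delta n$.

For an index $i$ covered by Lemma 3, comparison with $Z\cup Z_i$ gives
$$\dim M-\dim M(Z\cup Z_i)\le d\delta^2n\le\delta\varepsilon n\le\delta\kappa.$$
The space $M(Z\cup Z_i)$ lies in both $M$ and $M(Z_i)$. Hence
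$$\sigma_i(M)\le k(h_i+\delta)+\delta\kappa\le kh_i+2\delta\kappa.$$
For the at most $\delta n$ remaining indices, use $\sigma_i(M)\le\kappa d$. Summing,
$$\sum_i\sigma_i(M)\le kH+3\delta d\kappa n.\tag{7}$$

### Step 5: charging the indices outside $Z$

The spaces $Q_j/Q$, for $j\in A$, are linearly independent. Indeed, suppose $X_j\in Q_j$ and $\sum_jX_j\in Q$. Constraint $j$ is satisfied by the sum and by every $X_{j'}$ with $j'\ne j$. So $X_j$ satisfies it too, and $X_j\in Q$.

Moreover, $Q$ is the kernel of $X\mapsto\pi_jXv_j$ on $Q_j$. Thus
$$\dim(Q_j/Q)=\rho_j(Q_j,v_j)\ge h_j(Q_j)-D(A,j)\ge h_j-D(A,j).$$
At most $2\delta n$ indices lie outside $A\setminus Z$. Using (4),
$$\dim M\ge\sum_{j\in A\setminus Z}\big(h_j-D(A,j)\big)\ge H-4\delta dn.\tag{8}$$

Lemma 2, (7) and (8) give $\kappa(H-4\delta dn)\le kH+3\delta d\kappa n$. Since $\kappa-k=\varepsilon n$, this says
$$H\le\frac{7\delta d}{\varepsilon}\,\kappa=\frac7{20}\,\kappa,$$
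contradicting (5). Theorem 1 is proved. ∎

## 3. Arbitrary profiles

For real $t$, put
$$\varphi_t(U)=t\dim U-r(U),\qquad\Phi(t)=\max_U\varphi_t(U)\ge0.$$
Matrices with image in $U$ form a space of dimension $k\dim U$, on which the profile imposes at most $r(U)$ equations. So for *every* choice of columns, over any extension field,
$$\dim\{X\in K:\operatorname{im}X\subseteq U\}\ge\varphi_k(U),\qquad\dim K\ge\Phi(k).\tag{9}$$

**Theorem 4.** Keep the assumptions of Theorem 1 except (1).

* **(a)** Fix a maximizer $U^*$ of $\varphi_{k+\varepsilon n}$. With probability at least $1-e^{-\Gamma n}$, every $X\in K$ has image in $U^*$.
* **(b)** With probability at least $1-ke^{-\Gamma n}$, we have $\dim K\le\Phi(k)+2d\varepsilon n$.

*Proof.* (a) We may assume $U^*\ne\mathbb F^d$. Consider the profile $(V_i+U^*)/U^*$ in $\mathbb F^d/U^*$. For $U\supseteq U^*$, its rank function at $U/U^*$ is $r(U)-r(U^*)$. By maximality of $U^*$, this is at least $(k+\varepsilon n)\dim(U/U^*)$. So Theorem 1 applies to the quotient profile. Every $X\in K$ reduces modulo $U^*$ to a solution of that profile.

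(b) For $1\le a\le k$, fix a maximizer $U_a$ of $\varphi_{a+\varepsilon n}$. Projection onto the first $a$ coordinates preserves $\eta$-spreadness, so (a) applies in each dimension $a$. With the stated probability, for all $a$, every $X\in K$ supported on its first $a$ columns has image in $U_a$. Filtering by the last nonzero column gives $\dim K\le\sum_a\dim U_a$.

Evaluating $\varphi_{a+1+\varepsilon n}$ at $U_a$ shows that $\dim U_a\le\Phi(a+1+\varepsilon n)-\Phi(a+\varepsilon n)$. These bounds telescope:
$$\dim K\le\Phi(k+1+\varepsilon n)\le\Phi(k)+d(1+\varepsilon n)\le\Phi(k)+2d\varepsilon n.\qquad∎$$

## 4. Proofs of Theorems A–C

We use four observations throughout.

* **Puncturing.** A uniformly random column of the mother code in (P) is $\eta$-spread, by the distance assumption. Independently chosen coordinates are distinct with probability at least $n!/n^n\ge e^{-n}$. So failure probabilities for (P) are at most $e^n$ times those for (I).
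* **Union bounds.** Increasing $\Gamma$ in Theorems 1 and 4 absorbs that factor, the factor $k$, and union bounds over exponentially many profiles. The resulting $T$ remains polynomial.
* **Rank.** Theorem 1 with $d=1$ and all $V_i=0$ shows that typically $G$ has rank $k$. We always include this event.
* **Field size.** Since $k\ge2$, some $q+1$ hyperplanes cover $\mathbb F_q^k$. Thus $q+1\ge e^T$ automatically.

### Proof of Theorem A

(1) Let $\kappa=k+\varepsilon n/2<nR_{\mathcal F}$. For each $V\in\mathcal F$, fix a maximizer $U^*$ of $\varphi_\kappa$. For every $W\subsetneq U^*$,
$$r(U^*)-r(W)\le\kappa(\dim U^*-\dim W).$$
By the definition of $R_{\mathcal F}$, the space $U^*$ is not separating. By Theorem 4(a) and a union bound, typically every solution of every $V\in\mathcal F$ has two equal rows.

(2) Choose $V$ and a separating $U$ attaining $R_{\mathcal F}$. Then $\varphi_k(W)\le\varphi_k(U)-\varepsilon n$ for all $W\subsetneq U$. By (9), the solutions with image in $U$ form a space of dimension at least $\varphi_k(U)$.

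For $a\ne b$, let $W_{ab}=U\cap\{x_a=x_b\}\subsetneq U$. Apply Theorem 4(b), with slack $\varepsilon/(4d)$, to the profile $(V_i\cap W_{ab})_i$ inside $W_{ab}$. Typically its solution space has dimension at most $\varphi_k(U)-\varepsilon n/2$.

These $\binom d2<q$ proper subspaces cannot cover the space of solutions with image in $U$. So some solution has distinct rows. Since $G$ has rank $k$, they encode distinct codewords. ∎

### Proof of Theorem B

(1) Let
$$J=\Big\{(f_1,\dots,f_p):f_a\in G_{A_a}^\perp,\ \sum_af_a=0\Big\}.$$
Then
$$\dim\bigcap_aG_{A_a}=k-\sum_a\dim G_{A_a}^\perp+\dim J.\tag{10}$$
Each $G_{A_a}^\perp$ is the solution space of a profile of locality one. The space $J$ is the solution space of a profile inside $\{x\in\mathbb F^p:\sum_ax_a=0\}$, whose $i$-th constraint is that $x_a=0$ whenever $i\in A_a$. There are at most $2^{O(\ell n)}$ such profiles.

Specializing indeterminates cannot increase rank. So (9) and Theorem 4(b) show that typically all these profiles satisfy
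$$\Phi(k)\le\dim K(\widetilde G)\le\dim K(G)\le\Phi(k)+2d\varepsilon'n,$$
where $d$ is the locality and $\varepsilon'=\varepsilon/(4\ell)$. Substitute into (10) for both $G$ and $\widetilde G$.

(2) For sets of size at most $k$, the generic intersection formula of [BGM] states that
$$\dim\bigcap_{a\in I}\widetilde G_{A_a}=\max_{I=I_1\sqcup\dots\sqcup I_b}\Big(\sum_{c=1}^b\Big|\bigcap_{a\in I_c}A_a\Big|-(b-1)k\Big),$$
where the parts are nonempty. Under our hypothesis this is at most $k-\varepsilon n-\sum_{a\in I}t_a$. Part (1) now gives
$$\dim\sum_{a\in I}G_{A_a}^\perp\ge\sum_{a\in I}t_a\qquad\text{for every }I.$$
Rado's theorem says that subspaces have linearly independent representatives if any $j$ of them span dimension at least $j$. Apply it to $t_a$ copies of each $G_{A_a}^\perp$, and extend the representatives to a basis of the message space. ∎

### Proof of Theorem C

(1) Failure of average-radius $(\rho,L)$-list-decodability is described by at most $2^{(L+1)n}$ profiles of locality $L+1$. Their threshold is at least $1-\rho(1+1/L)$ [LMS, Theorem 3.4]. For the stated radius this equals $R+\varepsilon$, so Theorem A applies.

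(2) Failure is described by a family $\mathcal F$ of at most $(2\ell)^{(L+1)n}$ profiles of locality $d=L+1$ [LMS, Proposition 2.2]. We use two known facts about a random linear code of rate $R'$.

* Let $R'+\gamma<1$ and $L'=\lceil(\ell/(R'+\gamma))^{2(R'+\gamma)/\gamma}\rceil$. If $q>(2L')^{8/\gamma}$ and $n\ge8(L'^2+L')/\gamma$, the code is $(1-R'-\gamma,\ell,L')$-list-recoverable with probability at least $1-q^{-\gamma n/8}$. This is the bound of [BCDZ], in the form due to Goyal and Guruswami stated in [YZ, Section 3].
* If $R'\ge R_{\mathcal F}+\xi$, the code contains a member of $\mathcal F$ with probability at least $1-q^{d^2-\xi n}$ [LMS, Theorem 4.4].

Take $R'=R+\lfloor\varepsilon n/2\rfloor/n$, $\gamma=R+\varepsilon-R'\ge\varepsilon/2$ and $\xi=\varepsilon/8$. Then $L'\le L$, and the two facts force $R_{\mathcal F}>R'-\varepsilon/8\ge R+\varepsilon/4$. Apply Theorem A.

(3) Given an erasure pattern, let $V_i\subseteq C_1$ consist of the words supported on the erased entries of column $i$. This is a profile inside $C_1$. For a full-rank generator matrix of the second code, the pattern is correctable exactly when $K=0$.

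If $C_1\otimes C'$ corrects the pattern, (9) gives $\Phi(\dim C')=0$. This implies hypothesis (1) of Theorem 1. Apply that theorem and take a union bound over the $2^{mn}$ patterns.

(4) Put $\kappa=k+\varepsilon n/2$, $b=4/\varepsilon$ and $d=\lfloor b^2\rfloor+3$. For distinct $\alpha_1,\dots,\alpha_d\in\mathbb F_q$ and sets $e_1,\dots,e_n\subseteq[d]$, define
$$\Lambda=\operatorname{span}\{(1,\dots,1),(\alpha_1,\dots,\alpha_d)\},\qquad V_i=\{x:x|_{e_i}\in\Lambda|_{e_i}\}.$$
There are at most $q^d2^{dn}\le4^{dn}$ such profiles. Typically Theorem 4(a), with slack $\varepsilon/2$, holds for all of them. Assume this, and suppose that some $u_0,u_1$ have more than $\binom d2n$ bad values.

For each bad $\alpha$, fix a witnessing set $S_\alpha$ and a message $f_\alpha$ whose codeword agrees with $u_0+\alpha u_1$ on $S_\alpha$. A line $\{(\alpha,f+\alpha g)\}$ contains at most $n$ of the points $(\alpha,f_\alpha)$. Indeed, for each such point some $i\in S_\alpha$ has $(u_0[i],u_1[i])\ne(f\cdot v_i,\,g\cdot v_i)$, and agreement at $i$ then determines $\alpha$.

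We can therefore choose bad values $\alpha_1,\dots,\alpha_d$ greedily so that no three of their points are collinear. Let $e_i=\{a:i\in S_{\alpha_a}\}$. The matrix $X$ with rows $f_{\alpha_a}$ solves the resulting profile. Let $U$ be the maximizer of $\varphi_\kappa$ fixed for this profile. Then $U\supseteq\operatorname{im}X$. Also $U\supseteq\Lambda$, because adding $\Lambda$ does not change $r$.

For $I\subseteq[d]$ put $\operatorname{rk}I=\dim U|_I$. Non-collinearity gives $\operatorname{rk}I=|I|$ whenever $|I|\le3$. For $|I|\ge3$, the space $W=\{x\in U:x|_I\in\Lambda|_I\}$ has codimension $\operatorname{rk}I-2$ in $U$. Restriction to $e_i\cap I$ modulo $\Lambda$ factors through $\pi_i$ and kills $W$. Hence
$$\sum_i\max\{0,\operatorname{rk}(e_i\cap I)-2\}\le r(U)-r(W)\le\kappa(\operatorname{rk}I-2).\tag{11}$$

For $|I|\ge3$, define the *density* of $I$ as $(|I|-2)/(\operatorname{rk}I-2)$. Call $I$ *balanced* if none of its subsets has greater density. For balanced $I$, multiplying (11) by its density gives
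$$\sum_i(|e_i\cap I|-2)\le\kappa(|I|-2).$$
Since $\sum_i|e_i\cap I|\ge|I|(\kappa+\varepsilon n/2)$, every balanced set has size at most $b$.

A maximal set with $\operatorname{rk}I=|I|$ is balanced, so $\operatorname{rk}[d]\le b$. A set of maximum density is balanced, so every density is at most $b$. Thus $d-2\le b^2$, contrary to the choice of $d$. ∎

## 5. Duals of punctured AG codes

We now state and prove Corollary D precisely. Take a smooth projective geometrically irreducible curve of genus $g$ over $\mathbb F_q$, a set $\mathcal P$ of $N$ rational points, and a divisor $B$ with support disjoint from $\mathcal P$. Let $T$ be the constant for the desired conclusion of Theorems A–C, with $\Gamma+1$ in place of $\Gamma$. Assume
$$n\ge T,\qquad N\ge e^Tn,\qquad(4q)^g\le e^n,\qquad2g-2<\deg B<n.$$
Let $S$ be a uniformly random ordered $n$-tuple of distinct points of $\mathcal P$. The dual code $C_L(S,B)^\perp$ has dimension $k=n-\deg B+g-1$. Assume as before that $2\le k<(1-\varepsilon)n$.

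**Claim.** The desired conclusion holds for $C_L(S,B)^\perp$ with probability at least $1-e^{-\Gamma n}$.

*Proof.* Let $\omega$ be a canonical divisor. Up to scaling coordinates, $C_L(S,B)^\perp$ equals $C_L(S,B')$ for any divisor $B'\sim\omega+S-B$ with support disjoint from $S$ [St, Section 2.2]. All our conclusions are invariant under such scaling.

The degree $n+2g-2-\deg B$ of $B'$ is independent of $S$ and lies strictly between $2g-2$ and $n$. By Weil's bound, there are at most $(1+\sqrt q)^{2g}\le(4q)^g\le e^n$ divisor classes of this degree.

Before choosing $S$, use weak approximation to fix a representative $B'$ of each class with support disjoint from $\mathcal P$. Each mother code $C_L(\mathcal P,B')$ has dimension $k$ and relative distance at least $1-n/N\ge1-e^{-T}$. Its puncturing to $S$ therefore fails with probability at most $e^{-(\Gamma+1)n}$. A union bound over the classes proves the claim. ∎

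For square $q$, the Garcia–Stichtenoth tower has $N/g\to\sqrt q-1$ [St, Chapter 7]. Take a square $q=e^{O(T)}$ with $q\ge e^{3T}$, put $n=\lfloor e^{-T}N\rfloor$, and let $B$ be a multiple of one rational point omitted from $\mathcal P$. Far enough up the tower, $g\ln(4q)\le n$ and $g<\varepsilon n$. The hypotheses then hold for every $k$ with $\varepsilon n<k<(1-\varepsilon)n$, over a field of constant size.

## References

* [AGL] O. Alrabiah, V. Guruswami, R. Li. *Randomly punctured Reed–Solomon codes achieve list-decoding capacity over linear-sized fields.* arXiv:2304.09445.
* [BCDZ] J. Brakensiek, Y. Chen, M. Dhar, Z. Zhang. *Combinatorial bounds for list recovery via discrete Brascamp–Lieb inequalities.* 2025.
* [BDG] J. Brakensiek, M. Dhar, S. Gopi. *Generalized GM-MDS: polynomial codes are higher order MDS.* arXiv:2310.12888.
* [BDG2] J. Brakensiek, M. Dhar, S. Gopi. *Improved field size bounds for higher order MDS codes.* IEEE Trans. Inf. Theory 70 (2024).
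* [BDGZ] J. Brakensiek, M. Dhar, S. Gopi, Z. Zhang. *AG codes achieve list-decoding capacity over constant-sized fields.* arXiv:2310.12898.
* [BGM] J. Brakensiek, S. Gopi, V. Makam. *Generic Reed–Solomon codes achieve list-decoding capacity.* arXiv:2206.05256.
* [FKS] A. Ferber, M. Kwan, L. Sauermann. *List-decodability with large radius for Reed–Solomon codes.* arXiv, December 2020.
* [GG] R. Goyal, V. Guruswami. *Optimal proximity gaps for subspace-design codes and (random) Reed–Solomon codes.* 2025.
* [GGSW] R. Goyal, V. Guruswami, Y. Sun, M. Wootters. *Improved LCL equivalences and curve decoding alphabet sizes.* arXiv:2610.38862.
* [GM] V. Guruswami, J. Mosheiff. *Punctured low-bias codes behave like random linear codes.* Discrete Analysis 2024:4.
* [GST] E. Goldberg, C. Shangguan, I. Tamo. *List-decoding and list-recovery of Reed–Solomon codes beyond the Johnson radius for every rate.* IEEE Trans. Inf. Theory 69 (2023).
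* [GZ] Z. Guo, Z. Zhang. *Randomly punctured Reed–Solomon codes achieve the list decoding capacity over polynomial-size alphabets.* arXiv:2304.01403.
* [LMS] M. Levi, J. Mosheiff, N. Shagrithaya. *Random Reed–Solomon codes and random linear codes are locally equivalent.* arXiv:2406.02238.
* [RW] A. Rudra, M. Wootters. *Every list-decodable code for high noise has abundant near-optimal rate puncturings.* STOC 2014.
* [St] H. Stichtenoth. *Algebraic Function Fields and Codes*, 2nd ed. Springer, 2009.
* [YZ] C. Yuan, R. Zhu. *Thresholds for local coordinate-wise linear properties of random one-point AG codes.* arXiv:2610.12019.
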